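# NONEXISTENCE OF PEAKING FUNCTIONS ON A POLYNOMIALLY CONVEX ARC

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We construct a polynomially convex arc in $\mathbb C^2$ on which the polynomials are not dense in the continuous functions. This answers Gelfand's question: the interval is the maximal ideal space of a nontrivial uniform algebra. The same method gives a polynomially convex continuum on which polynomial approximation holds locally but not globally. It also gives a smoothly bounded pseudoconvex domain whose boundary points are all local peak points, although some are not peak points.

## 1. Introduction and results

For a compact set $K\subset\mathbb C^n$, let $\mathcal P(K)$ be the closure of the polynomials in $C(K)$. For a bounded domain $\Omega$, let $A(\Omega)$ be the algebra of functions holomorphic in $\Omega$ and continuous on $\overline\Omega$. A point $p$ is a *peak point* for one of these algebras if some member $f$ satisfies $f(p)=1$ and $|f|<1$ elsewhere. A point $p\in b\Omega$ is a *local peak point* if it is a peak point for $A(\Omega\cap U)$ for some neighborhood $U$ of $p$. We call $\Omega$ *B-regular* if every boundary point has a continuous plurisubharmonic (**psh**) peak function [SI2]. A uniform algebra is *normal* if, for any disjoint closed sets $E_0,E_1$, it contains a function equal to $0$ on $E_0$ and to $1$ on $E_1$.

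Which boundary points of a pseudoconvex domain are peak points? The survey [NOE] describes the extensive work on this question. An analytic disc in the boundary is the obvious obstruction, but Yu [YU] showed that it is not the only one. Starting from McKissick's normal algebra [MCK], he found a polynomially convex set $K\subset\mathbb C^2$ that has no analytic structure and yet has a point that is not a peak point. He then built a B-regular domain in $\mathbb C^3$ around $K$. His example leads to two old problems about uniform algebras.

The first is how simple such a set can be. If $K$ is polynomially convex and totally disconnected, then $\mathcal P(K)=C(K)$, so the first case to decide is that of an arc. Gelfand [GEL] asked in 1957 whether $C[0,1]$ is the only uniform algebra whose maximal ideal space is $[0,1]$. The finitely generated case asks whether $\mathcal P(K)=C(K)$ for every polynomially convex arc; see [STO]. This holds for smooth arcs [STL] and for rectifiable arcs [ALE]. Wilken [WIL] proved that a strongly regular uniform algebra on $[0,1]$ is trivial. The arcs of Wermer [WE1] and Rudin [RUD] on which approximation fails are not polynomially convex.

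The second is whether the obstruction must be local. In Yu's domain the bad point is not even a local peak point. Sibony [SI1] has a domain with a local peak point that is not a peak point, but its boundary contains discs. For algebras, it was asked at the 1965 Tulane symposium [BIR] whether a uniform algebra that is locally dense in the continuous functions on its maximal ideal space must contain them all. Positive answers are known for smooth generators on surfaces [IZZ] and for real-analytic generators [A-I].

As far as we know, both problems have remained open. We settle both in the negative.

**Theorem 1.** *There is a polynomially convex arc $K\subset\mathbb C^2$, of finite two-dimensional Hausdorff measure, such that*

(i) *$\mathcal P(J)\ne C(J)$ for every subarc $J$ of $K$, including $K$ itself;*

(ii) *$\mathcal P(K)$ is normal;*

(iii) *a dense subset of $K$ lies in a single Gleason part of $\mathcal P(K)$ and contains no peak point.*

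Thus $\mathcal P(K)$ is a nontrivial, normal, doubly generated uniform algebra with maximal ideal space $[0,1]$. Since Yu deduces B-regularity from normality, the set in [YU, Lemma 1] can be taken to be an arc.

Neither the dimension nor the size can be reduced. In $\mathbb C$, approximation holds on every arc. On a polynomially convex set of two-dimensional measure zero, the Hartogs–Rosenthal and Oka–Weil theorems put the conjugate coordinates in $\mathcal P(K)$, so again $\mathcal P(K)=C(K)$.

**Theorem 2.** *There is a polynomially convex continuum $K\subset\mathbb C^2$ such that the sets*
$$K^-=\{(z,w)\in K:\operatorname{Re}z\le1\},\qquad K^+=\{(z,w)\in K:\operatorname{Re}z\ge-1\}$$
*satisfy $\mathcal P(K^\pm)=C(K^\pm)$, but some point of $K$ is not a peak point for $\mathcal P(K)$. In particular, $\mathcal P(K)\neq C(K)$.*

Theorem 2 has the following consequence for domains.

**Theorem 3.** *There is a smoothly bounded pseudoconvex domain $\Omega\subset\mathbb C^3$ such that every boundary point is a local peak point, but some boundary point is not a peak point for $A(\Omega)$.*

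This domain is B-regular, because a local psh peak function extends after taking its maximum with a constant. In particular, its boundary contains no analytic disc.

The construction repeats one operation. We cut an analytic disc into two overlapping pieces and move them apart, so that they touch at only one point, but to very high order there. This changes the topology, while bounded holomorphic functions hardly notice the change. The underlying phenomenon, that bounded functions can be forced to agree on different sheets, goes back to Myrberg [MYR]. Tangent analytic sets occur in Kallin's nonlocal algebra [KAL]. Passing to a limit through rapidly decreasing perturbations of curves follows Wermer [WE2], and the passage from a compact set to a domain is the one used in [YU].

## 2. The construction of the examples

We write $\widehat Y$ for the polynomial hull of $Y$ and $\|\cdot\|_Y$ for the supremum norm on $Y$. Two points $u,v$ lie in the same *Gleason part* of a uniform algebra if there is a $\theta<2$ with
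$$|f(u)-f(v)|\le\theta\|f\|\qquad\text{for all }f\text{ in the algebra.}\tag{1}$$
This is an equivalence relation [GAM]. If (1) holds and $u\ne v$, then neither point is a peak point. Indeed, if $g$ peaked at $u$, the functions $(g^n-r)/(1-rg^n)$ would violate (1) for $r<1$ close to $1$ and $n$ large.

Put $Q=\{|\operatorname{Re}z|\le3,\ |\operatorname{Im}z|\le1\}$. A *chain* $\mathcal C$ consists of closed convex polygons $D_1,\dots,D_m\subset Q$, points $t_0,\dots,t_m$, and polynomials $f_1,\dots,f_m$ in $z$, subject to three conditions.

(C1) The points $t_{j-1}$ and $t_j$ are distinct interior points of $D_j$.

(C2) For $1\le j<m$ we have $f_{j+1}-f_j=c_j(z-t_j)^{N_j}$, where $c_j\neq0$ and the $N_j$ are distinct positive integers.

(C3) The graphs $\Gamma_j=\{(z,f_j(z)):z\in D_j\}$ satisfy $\Gamma_j\cap\Gamma_k=\emptyset$ whenever $|j-k|\ge2$.

We call $\Gamma_j$ a *link*, $D_j$ its *base*, and $t_{j-1},t_j$ its *marked points*. By (C2), the consecutive links $\Gamma_j$ and $\Gamma_{j+1}$ meet in exactly one point, which lies over $t_j$. Set $|\mathcal C|=\bigcup_j\Gamma_j$ and $N_0=N_m=1$.

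A *spline* is a function on $|\mathcal C|$ that equals a polynomial $p_j(z)$ on each $\Gamma_j$, where $(z-t_j)^{N_j}$ divides $p_{j+1}-p_j$ for $1\le j<m$. For each $j$, choose a polynomial congruent to $0$ modulo $(z-t_{j-1})^{N_{j-1}}$ and to $1$ modulo $(z-t_j)^{N_j}$. Use it on $\Gamma_j$, and use $0$ on the earlier links and $1$ on the later ones. This defines a spline $\sigma_j$, which we call the *step* at $\Gamma_j$.

**Lemma 1.** *The set $Y=|\mathcal C|$ is polynomially convex, and every spline belongs to $\mathcal P(Y)$.*

The polynomials $f_j$ are distinct, because $f_k-f_j$ is a sum of nonzero polynomials of different degrees. Hence any two of the curves $V_j=\{w=f_j(z)\}$ meet in a finite set. The polynomial $\prod_j(w-f_j(z))$ vanishes on $Y$, so $\widehat Y\subset\bigcup_jV_j$.

Suppose that $(z_0,w_0)\notin Y$ lies on $V_j$ and on no other $V_k$. Then $z_0\notin D_j$, so there is a polynomial $q$ with $q(z_0)=1$ and $|q|<1$ on $D_j$. The polynomials
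$$q(z)^n\prod_{k\ne j}(w-f_k(z))$$
have a fixed nonzero value at $(z_0,w_0)$ and tend to $0$ uniformly on $Y$. Thus $(z_0,w_0)\notin\widehat Y$, and $\widehat Y\setminus Y$ is finite.

A point of $\widehat Y\setminus Y$ would therefore be isolated in $\widehat Y$. The Oka–Weil theorem would give a polynomial close to $1$ at that point and close to $0$ on $Y$, which is impossible. So $\widehat Y=Y$.

Now enlarge the bases slightly to open sets, keeping nonconsecutive graphs disjoint. The union of the enlarged graphs cuts out a closed subvariety $V$ of a small Stein neighborhood of $Y$. A spline defines a holomorphic function on $V$, since on the $j$th and $(j+1)$st graphs it is the restriction of the polynomial
$$p_j+(w-f_j)\,\frac{p_{j+1}-p_j}{f_{j+1}-f_j}.$$
By Cartan's Theorem B, it extends holomorphically to the neighborhood. The Oka–Weil theorem completes the proof of Lemma 1.

We next describe how to *cut* a link $\Gamma_j$. Choose

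- a line $L$ that strictly separates $t_{j-1}$ from $t_j$;
- a point $t\in L\cap\operatorname{int}D_j$;
- a number $\eta>0$ smaller than the distances from $t_{j-1}$ and $t_j$ to $L$.

Let $\ell$ be the signed distance to $L$, with $\ell(t_{j-1})<0$. Replace $D_j$ by the two bases
$$D'=D_j\cap\{\ell\le\eta\},\qquad D''=D_j\cap\{\ell\ge-\eta\},$$
and insert $t$ between $t_{j-1}$ and $t_j$. Finally, replace the list of polynomials by
$$f_1,\dots,f_j,\quad f_j+g,\dots,f_m+g,\qquad\text{where } g=\varepsilon(z-t)^N .$$

The links over $D'$ and $D''$ are the *children* of $\Gamma_j$. Every other link has one child, with the same base. A spline gives a spline on the new chain when each child is assigned the polynomial of its parent.

To measure the effect of a cut, let $\mathcal S=(\Gamma_p,\dots,\Gamma_q)$ be a string of consecutive links, and put
$$d(\mathcal S)=\sup|F_p(t_{p-1})-F_q(t_q)|.$$
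The supremum is over all systems $(F_p,\dots,F_q)$ in which $F_i$ is holomorphic on $\operatorname{int}D_i$, $|F_i|\le1$, and $F_{i+1}-F_i$ vanishes to order at least $N_i$ at $t_i$ for $p\le i<q$. This number depends only on the bases, the marked points and the orders $N_i$. For a single link it is less than $2$, by the Schwarz–Pick lemma.

**Lemma 2.** *Fix $L$, $t$ and $\eta$.*

(i) *If $N$ exceeds all the $N_i$ and $\varepsilon>0$ is sufficiently small, depending on $N$, then the cut produces a chain.*

(ii) *If $\mathcal S_N$ is the string of children of the links in $\mathcal S$, then $\limsup_{N\to\infty}d(\mathcal S_N)\le d(\mathcal S)$.*

Conditions (C1) and (C2) are immediate. For (C3), first take $\varepsilon=0$. Nonconsecutive links are then disjoint. The only cases not covered by the old condition (C3) are $\Gamma_{j-1}$ with the link over $D''$, and $\Gamma_{j+1}$ with the link over $D'$. These pairs are disjoint because $t_{j-1}\notin D''$ and $t_j\notin D'$. Disjointness of compact sets persists for small $\varepsilon$, which proves (i).

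For (ii), we may assume that the cut link belongs to $\mathcal S$, since otherwise $d$ is unchanged. Take nearly extremal systems for $\mathcal S_N$ along a sequence $N\to\infty$ that realizes the upper limit. By Montel's theorem, we may assume that they converge locally uniformly. The marked points are interior points, so the limit system satisfies the conditions at all the old marked points.

The two limit functions on $\operatorname{int}D'$ and $\operatorname{int}D''$ agree to infinite order at $t$. Hence they agree on the convex set $\operatorname{int}D'\cap\operatorname{int}D''$. Together they form one holomorphic function, bounded by $1$, on
$$\operatorname{int}D'\cup\operatorname{int}D''=\operatorname{int}D_j.$$
The limit is thus an admissible system for $\mathcal S$. This proves Lemma 2.

We now perform infinitely many cuts. Let $\mathcal C_0$ have one link, with base $Q$, marked points $-2$ and $2$, and polynomial $0$. Let $\mathcal C_n$ be the chain obtained after $n$ cuts.

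The bases and marked points do not depend on the parameters $N$ and $\varepsilon$. We may therefore prescribe in advance the link to be cut and the data $L,t,\eta$ at every stage. We call such a prescription a *scheme*. We always take $\eta$ so small that $D'\cap D''$ has area at most $2^{-n}$ at the $n$th cut. The bases of each $\mathcal C_n$ then have total area at most $13$.

A *thread* is a sequence of links, one from each $\mathcal C_n$, in which every link is a child of the preceding one. Its bases decrease to a compact convex set. The parameters will be chosen so that its polynomials converge uniformly on $Q$. The *graph of the thread* is the graph of the limit function over the limit base.

For a link $\Gamma$ of any $\mathcal C_n$, let $K_\Gamma$ be the union of the graphs of all threads through $\Gamma$. Let $K$ be the union of the graphs of all threads. The thread that always passes from $\Gamma$ to the first child keeps the first marked point of $\Gamma$; denote by $u_\Gamma$ the point of its graph over that marked point. Define $v_\Gamma$ in the same way, using last children and the second marked point. Then $u_\Gamma\ne v_\Gamma$.

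**Lemma 3.** *For every scheme, the parameters $N,\varepsilon$ of the cuts can be chosen so that the sets $K_\Gamma$ are compact and the following statements hold.*

(i) *Let $\Gamma,\Gamma'$ be distinct links of the same chain. If they are not consecutive, then $K_\Gamma\cap K_{\Gamma'}=\emptyset$. If $\Gamma'$ immediately follows $\Gamma$, then the intersection is the single point $v_\Gamma=u_{\Gamma'}$.*

(ii) *$K$ is a polynomially convex continuum of finite two-dimensional Hausdorff measure.*

(iii) *If a step of some $\mathcal C_n$ is given by $p_j(z)$ on $\Gamma_j$, then the function given by $p_j(z)$ on $K_{\Gamma_j}$ belongs to $\mathcal P(K)$.*

(iv) *For each link $\Gamma$ there is a $\theta_\Gamma<2$ such that*
$$|P(u_\Gamma)-P(v_\Gamma)|\le\theta_\Gamma\|P\|_{K_\Gamma}\qquad\text{for every polynomial }P.\tag{2}$$

We choose the parameters inductively. When a link $\Gamma$ first appears, fix a number $\theta_\Gamma$ with $d(\Gamma)<\theta_\Gamma<2$. Let $\mathcal S_n(\Gamma)$ be the string of its descendants in $\mathcal C_n$. We shall maintain the inequality
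$$d(\mathcal S_n(\Gamma))<\theta_\Gamma\tag{3}$$
for every link $\Gamma$ of $\mathcal C_0,\dots,\mathcal C_n$.

Given $\mathcal C_n$, choose $r_n>0$, with $r_0\le1$ and $r_n\le r_{n-1}/2$, so small that:

(a) nonconsecutive links of $\mathcal C_n$ are more than $2r_n$ apart;

(b) the hull of the closed $r_n$-neighborhood of $|\mathcal C_n|$ lies within $2^{-n}$ of $|\mathcal C_n|$;

(c) for every step $\sigma$ of $\mathcal C_0,\dots,\mathcal C_n$, viewed as a spline on $\mathcal C_n$, there is a polynomial $P$ such that $|P(x)-\sigma(y)|\le2^{-n}$ whenever $y\in|\mathcal C_n|$ and $|x-y|\le r_n$;

(d) each base $D$ of $\mathcal C_n$ meets at most $2r_n^{-2}\operatorname{area}(D)$ squares of the square grid of mesh $r_n$.

Conditions (b) and (c) can be met by Lemma 1.

For the next cut, use Lemma 2(ii) to choose $N$ larger than all previous orders and so large that the finitely many inequalities (3) persist. Then choose $\varepsilon$ so small that Lemma 2(i) applies and $|g|,|g'|\le r_n/2$ on $Q$. This completes the induction.

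Along any thread, the polynomial at stage $n$ differs from the limit function by at most $r_n$ on $Q$, and its derivative is bounded by $1$ there. The threads form a compact space in the product topology, so each $K_\Gamma$ is compact. The bases of the children of a link cover its base. Consequently, for each link $\Gamma$ of $\mathcal C_n$,
$$\text{each of }\Gamma,\ K_\Gamma\text{ lies within distance }r_n\text{ of the other, measured in the }w\text{-direction.}\tag{4}$$

The first assertion of (i) follows from (a) and (4). Now let $\Gamma'$ immediately follow $\Gamma$, and suppose that the graphs of a thread through $\Gamma$ and of a thread through $\Gamma'$ meet. By the first assertion, their links are consecutive at every later stage. They are therefore always the last descendant of $\Gamma$ and the first descendant of $\Gamma'$. Their polynomials differ by the same expression $c_j(z-t_j)^{N_j}$ at every stage, and hence so do their limits. The graphs thus meet exactly over $t_j$. This proves (i).

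By (4), $K$ is the Hausdorff limit of the connected sets $|\mathcal C_n|$, so it is connected. By (b) and (4), $\widehat K$ lies within $2^{-n}+r_n$ of $K$ for every $n$. Hence $\widehat K=K$. By (d), (4) and the bound on derivatives, $K$ is covered by at most $26r_n^{-2}$ sets of diameter at most $4r_n$. This proves (ii).

The function in (iii) is well defined by (i). By (c) and (4), it is a uniform limit of polynomials on $K$.

Finally, let $P$ be a polynomial, and let $Y_n$ be the union of the links in $\mathcal S_n(\Gamma)$. On their bases put $F_i(z)=P(z,f_i(z))$. The difference $F_{i+1}-F_i$ is divisible by $f_{i+1}-f_i$, so it vanishes to order at least $N_i$ at $t_i$. By (3), the values of $P$ over the first and last marked points of the string differ by at most $\theta_\Gamma\|P\|_{Y_n}$. These two points of $Y_n$ converge to $u_\Gamma$ and $v_\Gamma$, and $Y_n$ converges to $K_\Gamma$ by (4). Letting $n\to\infty$ gives (2). Lemma 3 is proved.

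We now turn to the proof of Theorem 1. We need a scheme in which the bases become small.

Consider a link with base $D$ and marked points $a,b$. Let $M$ be a vertical line near the middle of the horizontal extent of $D$, passing through neither marked point. If $M$ separates $a$ from $b$, cut along $M$.

Otherwise, choose $t\in\operatorname{int}D$ strictly on the other side of $M$ and not collinear with $a,b$. Cut along the line through $t$ and $(a+b)/2$, with $t$ as the new marked point. Now $M$ separates the marked points of each child, so we can cut both children along $M$.

In either case, if the numbers $\eta$ are small, every resulting base has at most $2/3$ of the horizontal extent of $D$. Do this for every link of the chain. Then do the same with horizontal lines, and repeat these two rounds indefinitely. The largest diameter of a base tends to $0$. Apply Lemma 3 to this scheme. By (4) and the bound on derivatives,
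$$\max_{\Gamma\in\mathcal C_n}\operatorname{diam}K_\Gamma\longrightarrow0.\tag{5}$$

To see that $K$ is an arc, assign the interval $[0,1]$ to the initial link. At each cut, give the two closed halves of the interval of the cut link to its children, in order. Every link is cut in every round, so the lengths of the intervals $I_\Gamma$ tend uniformly to $0$.

For $s\in[0,1]$, choose a thread whose intervals all contain $s$. Its graph is a single point $\gamma(s)$. If there are two such threads, they give the same point $v_\Gamma=u_{\Gamma'}$. We have $\gamma(I_\Gamma)=K_\Gamma$, so $\gamma$ maps onto $K$ and is continuous by (5). For large $n$, two distinct parameters lie in the intervals of distinct nonconsecutive links. Hence $\gamma$ is injective by Lemma 3(i).

Every subarc $J$ contains some $K_\Gamma$. A continuous function on $J$ of norm $1$, equal to $1$ at $u_\Gamma$ and to $-1$ at $v_\Gamma$, cannot be approximated by polynomials, because of (2). This proves (i).

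By (2) and Lemma 3(i), all the points $u_\Gamma,v_\Gamma$ lie in the Gleason part of $\gamma(0)$. They are dense by (5), and by the remark following (1) none of them is a peak point. This proves (iii).

For (ii), let $E_0,E_1\subset K$ be disjoint closed sets. Write $K_j=K_{\Gamma_j}$ for the links $\Gamma_1,\dots,\Gamma_m$ of $\mathcal C_n$. By (5), we can take $n$ so large that no $K_j$, and no union $K_j\cup K_{j+1}$, meets both $E_0$ and $E_1$.

For $0\le j\le m$, put $e_j=1$ if $K_j$ or $K_{j+1}$ meets $E_1$, and $e_j=0$ otherwise; here $K_0=K_{m+1}=\emptyset$. By Lemma 3(iii), the function
$$e_0+\sum_{j=1}^m(e_j-e_{j-1})\sigma_j$$
belongs to $\mathcal P(K)$. On $K_j$ it equals $e_{j-1}+(e_j-e_{j-1})\sigma_j$. It is therefore $1$ on $E_1$ and $0$ on $E_0$. The proof of Theorem 1 is complete.

For Theorem 2 we use another scheme, in which the bases become thin but stay long. Call $\{\operatorname{Re}z<-1\}$ and $\{\operatorname{Re}z>1\}$ the *left* and *right zones*. The *sides* of a base $D$ are the segments $D\cap\{\operatorname{Re}z=\pm1\}$.

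We say that $D$ is *trapezoidal* if it has interior points in both zones and $D\cap\{|\operatorname{Re}z|\le1\}$ is the convex hull of its sides. Suppose that such a base is cut along a line meeting its interior in both zones. Then, for small $\eta$, both new bases are trapezoidal. A link is *long* if its base is trapezoidal and it has one marked point in each zone. The initial link is long.

We claim that a long link can be replaced by three long links whose right sides have at most $2/3$ of the original length. Let $p$ and $q$ be its marked points in the left and right zones, respectively. Let $c$ be the midpoint of its right side, which is an interior point of its base $D$.

Rotate the line through $p$ and $c$ slightly about $c$, so that it strictly separates $p$ from $q$. If $q$ is off the original line, one of the two directions of rotation achieves this. If $q$ is on it, either direction does. The rotated line meets $\operatorname{int}D$ in both zones. Cut along it, with a new marked point $t$ in the right zone. For small $\eta$, both right sides are shortened as required, and the child with marked points $p,t$ is long.

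The other child has both marked points $t,q$ in the right zone. Choose an interior point $t'$ of its base in the left zone, not collinear with $t,q$. Cut along the line through $t'$ and $(t+q)/2$, with $t'$ as the new marked point. Both resulting links are long, and the claim follows.

Apply this operation to every link. Then apply its mirror image to every link, and repeat these two rounds indefinitely. At the end of every round all links are long, and the lengths of all sides tend uniformly to $0$. The limit base of each thread is a convex set that reaches both lines $\operatorname{Re}z=\pm1$ and meets $\operatorname{Re}z=0$ in one point. It is therefore a segment.

Let $K$ be given by Lemma 3. It is a polynomially convex continuum, and by (2) the points $u_\Gamma,v_\Gamma$ are not peak points for $\mathcal P(K)$. It remains to prove that $\mathcal P(K^-)=C(K^-)$; the argument for $K^+$ is symmetric.

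Suppose not. By the Hahn–Banach and Krein–Milman theorems, the unit ball of the measures annihilating $\mathcal P(K^-)$ has an extreme point $\mu\neq0$. Let $S$ be its support. By de Branges' lemma, every real-valued function in $\mathcal P(S)$ is constant; see [GAM].

At the end of a round, the marked points alternate between the two zones, starting on the left. Points over the right zone do not belong to $K^-$. Thus Lemma 3(i) shows that $K^-$ is the disjoint union of the compact sets
$$K^-\cap K_{\Gamma_1},\qquad K^-\cap(K_{\Gamma_2}\cup K_{\Gamma_3}),\qquad K^-\cap(K_{\Gamma_4}\cup K_{\Gamma_5}),\quad\dots$$
The set $K^-$ is polynomially convex, being the intersection of $K$ with a closed half-space. By the Oka–Weil theorem, the characteristic functions of the displayed sets belong to $\mathcal P(K^-)$. Hence $S$ lies in just one of them.

This holds at the end of every round, so the graphs of at most two threads meet $S$. Consequently, $z(S)$ lies in the union of two segments, and $z$ is at most two-to-one on $S$.

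By Lavrentiev's theorem, polynomials are dense in the continuous functions on a union of two segments. Thus $\operatorname{Re}z$ and $\operatorname{Im}z$ belong to $\mathcal P(S)$, and so they are constant on $S$. It follows that $S$ has at most two points. No nonzero measure on such a set annihilates the polynomials. This contradiction proves Theorem 2.

To obtain the domain in Theorem 3, we use the following result of Catlin, as in [YU, Proposition 2]; see also [STO].

**Proposition 4.** *Every compact polynomially convex set $K\subset\mathbb C^n$ is the zero set of a nonnegative $C^\infty$ psh exhaustion function $\phi$ that is strictly psh on $\mathbb C^n\setminus K$.*

Apply this to the continuum $K$ of Theorem 2. By Sard's theorem, after multiplying $\phi$ by a positive constant, we may assume that $1$ is a regular value. Let $\Omega$ be the component containing $K\times\{0\}$ of
$$\{(z,w,\zeta)\in\mathbb C^3:\ |\zeta|^2+\phi(z,w)<1\}.$$
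Then $\Omega$ is smoothly bounded and pseudoconvex, and it contains $K\times\{|\zeta|<1\}$.

Every boundary point outside $K\times\{|\zeta|=1\}$ is strongly pseudoconvex, so its Levi polynomial gives a local peak function. Now let $p=(y,\zeta_0)$, with $y\in K$ and $|\zeta_0|=1$. At least one of the inequalities $\operatorname{Re}z<1$ and $\operatorname{Re}z>-1$ holds at $y$. By symmetry, assume the first, and put
$$X=\overline\Omega\cap\{\operatorname{Re}z\le1\}.$$

Let $\nu$ be a probability measure on $X$ representing $p$ for $\mathcal P(X)$. Since $|\zeta|\le1$ on $X$ and $\int\zeta\,d\nu=\zeta_0$, the measure is carried by
$$X\cap\{\zeta=\zeta_0\}=K^-\times\{\zeta_0\}.$$
As $\mathcal P(K^-)=C(K^-)$, it must be the point mass at $p$.

Bishop's theorem states that, for a uniform algebra on a compact metric space, a point whose only representing measure is the point mass is a peak point [GAM]. Thus $p$ is a peak point for $\mathcal P(X)$, and hence for $A(\Omega\cap\{\operatorname{Re}z<1\})$. Every boundary point of $\Omega$ is therefore a local peak point.

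Finally, let $\Gamma$ be the initial link, and let $f\in A(\Omega)$. For $0<r<1$, the function $f(\cdot,\cdot,r)$ is holomorphic near $K$. It belongs to $\mathcal P(K)$ by the Oka–Weil theorem, so it satisfies (2). Letting $r\to1$, we obtain
$$|f(u_\Gamma,1)-f(v_\Gamma,1)|\le\theta_\Gamma\|f\|_{\overline\Omega}.$$
Since $\theta_\Gamma<2$, the remark following (1) shows that the boundary point $(u_\Gamma,1)$ is not a peak point for $A(\Omega)$. This proves Theorem 3.
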